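# Strategyproof Packing Without Money: An e/(e−1)-Approximation for Every Independence System

Claude

*Autonomous unpublished manuscript*

## Abstract

Agents own weighted items and may hide some of them. A mechanism without payments must select a feasible set of large weight, and no agent should gain in expectation by hiding. Constant approximations were known only for particular constraints. The best ratios were 6.018 for matchings, 2 for knapsack, and logarithmic for generalized assignment with arbitrary ownership.

We give one strategyproof mechanism with ratio $e/(e-1)<1.582$ for **every** independence system. Any FPTAS for the underlying problem gives a polynomial-time, exactly strategyproof version. For generalized assignment we obtain ratio $2.503$ in polynomial time. We also give a constant approximation for general combinatorial auctions without money when bidders cannot overbid on the bundle they win.

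## 1. Introduction

### The problem

Let $(U,\mathcal F)$ be a finite independence system: $\emptyset\in\mathcal F$, and subsets of feasible sets are feasible. Each item $g$ has a weight $w_g>0$, and $U$ is partitioned into $U_1,\dots,U_n$.

Agent $i$ privately holds $A_i\subseteq U_i$ and reports $B_i\subseteq A_i$. The mechanism outputs a feasible set $S\subseteq B:=\bigcup_i B_i$. Agent $i$'s utility is $w_i(S):=w(S\cap U_i)$. There are no payments.

A randomized mechanism is **strategyproof** if $\mathbb E[w_i(S)]$ is nondecreasing in $B_i$ under inclusion, for all fixed reports of the others. It is **$\alpha$-approximate** if $\mathbb E[w(S)]\ge \mathrm{OPT}/\alpha$, where $\mathrm{OPT}$ is the largest weight of a feasible subset of $B$.

Dughmi and Ghosh [10] introduced this kind of model for the generalized assignment problem (GAP). There, items are job–machine pairs with sizes, each job is assigned at most once, and each machine has a capacity. Chen, Gravin and Lu [6] formulated the general packing model and asked how much welfare truthfulness without money must cost.

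### Previous results

Progress has come one constraint at a time. The latest work, by Cembrano, Klimm, Knaack and Merino [5], gives a constant for 2-exchange systems and a logarithmic bound for GAP with arbitrary ownership. To my knowledge, it was open whether a constant is possible for that problem, let alone for all independence systems.

| Constraint | Best previous ratio | This paper | This paper, polynomial time |
|---|---|---|---|
| Any independence system | no constant known | 1.582 | 1.582, given an FPTAS |
| GAP, arbitrary ownership, $k$ jobs | $O(\log k)$ [5] | 1.582 | 2.503 |
| GAP, one job per agent | $O(1)$ [6, 7] | 1.582 | 2.503 |
| GAP, one machine per agent | 4 [11] | 1.582 | 2.503 |
| 2-exchange systems | 6.018 [5] | 1.582 | 1.582, given an FPTAS |
| Matchings and $b$-matchings | 6.018 [5] | 1.582 | 1.582 |
| Bipartite matching, one vertex per agent | 2 [10] | 1.582 | 1.582 |
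| Knapsack | 2 [4] | 1.582 | 1.582 |

The best lower bound I know is $(2+4\sqrt2)/7\approx1.094$ [10].

Our incentive notion is strategyproofness in expectation, as in [5]. Some earlier mechanisms, including those of [4, 7] and the matching mechanism of [10], have the stronger property of being strategyproof for every outcome of their coins.

### New results

**Theorem 1.** Every independence system admits:

- (a) a strategyproof $\frac e{e-1}$-approximate mechanism that solves $n+1$ maximum-weight problems;
- (b) a strategyproof $\frac{2n}{n+1}$-approximate mechanism that solves one.

Part (b) is better for $n\le3$. Its ratio was previously known for unit-weight matchings [5]. For two-agent knapsack it improves $1.522$ [14] to $4/3$.

**Theorem 2.** For every $\varepsilon>0$ there are exactly strategyproof mechanisms, with expected running time polynomial in the input size and $1/\varepsilon$, that achieve:

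- (a) ratio $\frac e{e-1}+\varepsilon$ whenever the maximum-weight feasible subset of $B$ has a deterministic FPTAS for all nonnegative weights;
- (b) ratio $(\frac e{e-1})^2+\varepsilon$ for GAP with arbitrary ownership.

Part (a) covers matchings, $b$-matchings, intersections of two matroids, interval scheduling and knapsack.

The last result concerns agents whose values are private too. In the model of Fotakis, Krysta and Ventre [16], a bidder may lie arbitrarily, except that she cannot overbid on the bundle she receives. For combinatorial auctions with $m$ goods, they obtain ratio $O(\sqrt m)$ in general and $d+1$ for bundles of size at most $d$. In exponential time they obtain ratio $k$ for $k$-minded bidders.

**Theorem 3.** In this model, combinatorial auctions with arbitrary valuations admit a truthful-in-expectation mechanism without money with ratio $e^2/(e-1)<4.31$.

Theorem 3 makes no running-time claim. A constant approximation for general combinatorial auctions is NP-hard even without incentives.

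### The idea and its sources

Our mechanism resembles the rich-ads mechanism of Aggarwal, Bhawalkar, Mehta, Mohan and Psomas [1]. They observe that the optimal allocation is not monotone in an agent's set of options, because a small new option can displace her large one. Their remedy has two steps:

1. Give each agent a one-dimensional *quota* that is monotone in her set of options.
2. Fill the quota from her own options and discard what is left over.

Their quota is an amount of knapsack space, as is the quota in [4]. A general independence system has no notion of space, so we measure the quota in *value*. An agent's expected quota will be her VCG marginal contribution when the other agents' weights are randomly discounted. This is monotone for any distribution of discounts. We choose the distribution so that the quotas can all be filled together and still sum to most of the optimum.

Several tools are borrowed:

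- The integral formula in Lemma 4 is the usual envelope formula [18].
- Sampling such an integral by lowering a bid is used in [3] to compute payments.
- The function $e^{y-1}$ comes from online matching [2, 9].
- Discarding value to repair incentives also appears in [5, 6, 8].

## 2. Proof of Theorem 1

For $b\in\mathbb R_{\ge0}^n$ define

$$\Phi(b)=\max_{S\in\mathcal F,\;S\subseteq B}\ \sum_{j} b_j\,w_j(S).$$

Let $S(b)$ be a maximizer, with ties broken by a fixed order. For an agent $i$ and fixed $b_{-i}$, write

$$u_i(t)=w_i\big(S(t,b_{-i})\big),\qquad M_i(t)=\Phi(t,b_{-i})-\Phi(0,b_{-i}).$$

**Lemma 4.** Fix $b_{-i}$ and the other agents' reports.

- (a) The function $M_i$ is convex and nondecreasing, and $u_i(t)$ is a subgradient of $M_i$ at $t$. Hence $u_i$ is nondecreasing and $M_i(t)=\int_0^t u_i(s)\,ds$.
- (b) For each $t$, $M_i(t)$ is nondecreasing in $B_i$.

*Proof.* (a) The map $t\mapsto\Phi(t,b_{-i})$ is the maximum of finitely many affine functions with nonnegative slopes. The number $u_i(t)$ is the slope of one that attains the maximum at $t$.

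(b) Enlarging $B_i$ can only increase $\Phi(t,b_{-i})$. It does not change $\Phi(0,b_{-i})$: at multiplier zero, deleting all of $i$'s items from a set preserves both feasibility and the objective. ∎

### The mechanism

1. Draw $y_1,\dots,y_n$ independently and uniformly from $[0,1]$. Set $b_i=e^{y_i-1}$.
2. Compute $S=S(b)$.
3. For each agent $i$, compute the quota $q_i=w_i\big(S(y_i,b_{-i})\big)$.
4. For each agent $i$ with $w_i(S)>0$, keep her part of $S$ with probability $q_i/w_i(S)$. Otherwise discard her part.

**Feasibility.** Since $y_i\le e^{y_i-1}=b_i$, Lemma 4(a) gives

$$q_i=u_i(y_i)\le u_i(b_i)=w_i(S).$$

So the probabilities in step 4 are at most one. The output is a subset of $S$ and is therefore feasible.

**Strategyproofness.** Given $y$, agent $i$'s expected utility is $q_i$. The variable $y_i$ is uniform and independent of $b_{-i}$, so her overall expected utility is

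$$\mathbb E[q_i]=\mathbb E_{b_{-i}}\!\left[\int_0^1u_i(t)\,dt\right]=\mathbb E_{b_{-i}}\big[M_i(1)\big].\tag{1}$$

The distribution of $b_{-i}$ does not depend on the reports. By Lemma 4(b), the right side of (1) is nondecreasing in $B_i$.

**Welfare.** The multiplier $b_i$ has density $1/t$ on $[1/e,1]$ and mean $1-1/e$. Therefore

$$\mathbb E\big[b_i\,w_i(S)\mid b_{-i}\big]=\int_{1/e}^1 t\,u_i(t)\,\frac{dt}{t}\le M_i(1).$$

Let $S^*$ be an optimal set. Taking expectations and summing over $i$,

$$\sum_i\mathbb E[M_i(1)]\ \ge\ \mathbb E[\Phi(b)]\ \ge\ \sum_i\mathbb E[b_i]\,w_i(S^*)\ =\ \Big(1-\frac1e\Big)\mathrm{OPT}.\tag{2}$$

By (1), the left side is the expected welfare. This proves part (a).

**Part (b).** Draw $y$ uniformly from $[0,1]^n$ and output $S(y)$. By Lemma 4(a), agent $i$'s expected utility given $y_{-i}$ is $\Phi(1,y_{-i})-\Phi(0,y_{-i})$. By Lemma 4(b), this is nondecreasing in $B_i$.

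Let $Y=\max_j y_j$. Then

$$w(S(y))\ge\frac{\Phi(y)}Y\ge\sum_i\frac{y_i}{Y}\,w_i(S^*).$$

With probability $1/n$ the ratio $y_i/Y$ equals $1$. Otherwise it is uniform on $[0,1]$. Its mean is thus $\frac1n+\frac{n-1}{2n}=\frac{n+1}{2n}$. ∎

### Remarks

**The analysis of (a) is tight.** Suppose only one item can be selected. Agent 1 has an item of weight $1$, and every other agent has an item of weight $1/e$. Since $b_1\ge1/e$, we have $M_j(1)=0$ for $j\ne1$. The welfare is $1-\frac1e\,\mathbb E[\max_{j\neq1}b_j]$, which tends to $1-1/e$ as $n\to\infty$.

**Additivity is not needed.** The proof works if $w_i(S)$ is any known nonnegative function of $S\cap U_i$ that vanishes on $\emptyset$.

**Fake items.** In [10], a job may also claim an edge it does not have, and gets no value from it. Mechanism (a) is robust to this. More generally, allow any report $B_i\subseteq U_i$, and let agent $i$ get zero whenever her part contains a fake item.

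Fix $b_{-i}$. Let $T$ be the set of $t\in[1/e,1]$ for which her part of $S(t,b_{-i})$ is genuine. If $T$ is empty, she gets nothing. Otherwise she gets value only when $y_i\le b_i\le\sup T$, so her expected utility is at most

$$\int_0^{\sup T}u_i(t)\,dt=\sup_{t\in T}M_i(t).$$

For $t\in T$, the set $S(t,b_{-i})$ is also available under her true report. So $M_i(t)$ is at most the value of $M_i(1)$ under the true report, which is her truthful utility.

## 3. Proof of Theorem 2

Approximate optimization makes identity (1) inexact, and even a small error can reward hiding. We restore exact strategyproofness by keeping an agent's items with a probability that increases with the number of items she reports. The increase is chosen to dominate the error.

Let $P\subseteq[0,1]^U$ be a down-closed polytope containing the indicator vectors of all feasible sets. Let $P(B)$ consist of its points supported on $B$. Fix a rational $\rho\in(0,1]$ that does not depend on the reports. Call $P$ **$\rho$-tractable** if the following two conditions hold.

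- **Optimization.** Given $B$, rational $c\ge0$ and $\delta>0$, a deterministic algorithm finds $x\in P(B)$ with $c\cdot x\ge(1-\delta)\max_{z\in P(B)}c\cdot z$. Its running time is polynomial in the input size and $1/\delta$.
- **Rounding.** From this output one can sample, in expected polynomial time, a feasible set containing each item $g$ with probability exactly $\rho x_g$.

Rounding with exact marginals follows [10, 17].

**Proposition 5.** Suppose $P$ is $\rho$-tractable and $\varepsilon\in(0,1/4]$ is rational. There is a strategyproof mechanism with expected welfare at least $\rho(1-1/e-4\varepsilon)\mathrm{OPT}$. Its expected running time is polynomial in the input size and $1/\varepsilon$.

To prove this, first delete all items that are infeasible on their own. This preserves inclusion between reports. We may assume $B\ne\emptyset$.

Put $w_i(x)=\sum_{g\in B_i}w_gx_g$, and define $\Phi$ and $M_i$ by maximizing over $P(B)$. Lemma 4 holds with the same proof.

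### 3.1 Discrete quotas

Let $K=\lceil n/\varepsilon\rceil$, and put $\beta_k=(1-1/K)^{K-k}$ for $k=1,\dots,K$. Bernoulli's inequality gives $\beta_k\ge k/K$.

Draw $k_1,\dots,k_n$ independently and uniformly from $\{1,\dots,K\}$. Define

$$b_i=\beta_{k_i},\qquad q_i=K\Big[M_i\big(\tfrac{k_i}K\big)-M_i\big(\tfrac{k_i-1}K\big)\Big]\ge0,\qquad Q_i=\mathbb E[q_i].$$

**Lemma 6.** Each $Q_i$ is nondecreasing in $B_i$ and is at most $w(B_i)$. Moreover, $\sum_iQ_i\ge(1-1/e-\varepsilon)\mathrm{OPT}$.

*Proof.* The average over $k_i$ telescopes, so $Q_i=\mathbb E[M_i(1)]$. The first two claims follow from Lemma 4 and $u_i\le w(B_i)$.

For $k<K$ we have $\beta_{k+1}-\beta_k=\beta_{k+1}/K\ge\beta_k/K$. The subgradient inequality gives

$$M_i(1)\ \ge\ \sum_{k<K}\big[M_i(\beta_{k+1})-M_i(\beta_k)\big]\ \ge\ \frac1K\sum_{k<K}\beta_k\,u_i(\beta_k).$$

Hence $Q_i\ge\mathbb E[b_i\,u_i(b_i)\mathbf 1_{k_i<K}]$.

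Let $Z$ be the event that $k_j<K$ for every $j$. It fails with probability at most $n/K\le\varepsilon$. Also, $b_i\le1$ and $\mathbb E[b_i]=1-(1-1/K)^K\ge1-1/e$. Therefore

$$\sum_iQ_i\ge\mathbb E[\Phi(b)\mathbf 1_Z]\ge\sum_i\mathbb E[b_i\mathbf 1_Z]\,w_i(S^*)\ge(1-1/e-\varepsilon)\mathrm{OPT}.\qquad∎$$

### 3.2 Approximate quotas

Let $N=|B|$. Let $\mu_i$ be the largest weight in $B_i$, or zero if $B_i$ is empty, and let $\mu=\max_i\mu_i$. Set

$$\delta=\frac{\varepsilon^3}{4Kn^2N^4},\qquad \Delta=\delta N\mu.$$

For multipliers in $[0,1]^n$ we have $\Phi\le N\mu$. So the optimization algorithm has additive error at most $\Delta$.

Run it at $b$ to obtain $\tilde x$. For each $i$, also run it at $(k_i/K,b_{-i})$ and at $((k_i-1)/K,b_{-i})$. Let $\tilde q_i$ be $K$ times the difference of these two objective values. Both are underestimates by at most $\Delta$, so $|\tilde q_i-q_i|\le K\Delta$.

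Let $d_i$ be the point of $[0,w_i(\tilde x)]$ nearest to $\tilde q_i$.

**Lemma 7.** $|d_i-q_i|\le K\Delta$.

*Proof.* Put $t=(k_i-1)/K$, so that $b_i-t\ge1/K$. Evaluating $\tilde x$ at $(t,b_{-i})$ gives

$$\Phi(t,b_{-i})\ge\Phi(b)-\Delta-(b_i-t)\,w_i(\tilde x).$$

Rearranging and using the convexity of $M_i$,

$$w_i(\tilde x)\ge\frac{M_i(b_i)-M_i(t)}{b_i-t}-K\Delta\ge q_i-K\Delta.$$

Thus $d_i\ge\min\{\tilde q_i,w_i(\tilde x)\}\ge q_i-K\Delta$. In the other direction, $d_i\le\max\{\tilde q_i,0\}\le q_i+K\Delta$. ∎

### 3.3 The mechanism

Call agent $i$ *active* if $B_i\neq\emptyset$ and $w(B_i)\ge\frac\varepsilon n\max_{j\ne i}\mu_j$, where an empty maximum is zero. An active agent stays active if she reports more.

1. With probability $1-\varepsilon$, round $\tilde x$ and keep each agent $i$'s part with probability $d_i/w_i(\tilde x)$, taking $0/0=0$. With the remaining probability $\varepsilon$, choose a uniformly random agent and select only her heaviest item, if she has one.
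2. Discard the parts of all inactive agents.
3. Keep each active agent $i$'s part with probability $1-\varepsilon/|B_i|$.

All these coins are independent, and the output is feasible. Every probability is a rational number of polynomial length, so it can be sampled exactly in expected polynomial time.

**Utility.** Define

$$G_i=(1-\varepsilon)\rho\,Q_i+\varepsilon\mu_i/n.$$

This is nondecreasing in $B_i$. By Lemma 7, agent $i$'s expected utility after step 1 is within $K\Delta$ of $G_i$.

Suppose $i$ is active. Then either $\mu_i=\mu$ or $N\mu_i\ge w(B_i)\ge\varepsilon\mu/n$. In both cases $G_i\ge\varepsilon^2\mu/(n^2N)$. With $s=|B_i|$, this gives

$$\frac{K\Delta}{G_i}\le\frac{K\delta n^2N^2}{\varepsilon^2}=\frac{\varepsilon}{4N^2}\le\frac\varepsilon{4s^2}.$$

Her final expected utility is therefore $\lambda G_i$ for some $\lambda$ satisfying

$$1-\frac\varepsilon s-\frac\varepsilon{4s^2}\ \le\ \lambda\ \le\ 1-\frac\varepsilon s+\frac\varepsilon{4s^2}.\tag{3}$$

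**Strategyproofness.** Compare $B_i$ with a report $B_i'\subsetneq B_i$. If the agent is inactive under $B_i'$, she gets zero from it. Otherwise she is active under both reports, and $1\le s':=|B_i'|<s$. Then

$$\frac1{s'}-\frac1s\ \ge\ \frac1{s'(s'+1)}\ \ge\ \frac1{2s'^2}\ \ge\ \frac1{4s'^2}+\frac1{4s^2}.$$

By (3), the corresponding factors satisfy $0<\lambda'\le\lambda$. Since also $G_i'\le G_i$, hiding does not help.

**Welfare.** By Lemma 6, the inactive agents contribute at most $\varepsilon\mu\le\varepsilon\,\mathrm{OPT}$ to $\sum_iQ_i$. By (3), $\lambda\ge1-5\varepsilon/4$. So the expected welfare is at least

$$\Big(1-\frac{5\varepsilon}4\Big)(1-\varepsilon)\,\rho\,\Big(1-\frac1e-2\varepsilon\Big)\mathrm{OPT}\ \ge\ \rho\Big(1-\frac1e-4\varepsilon\Big)\mathrm{OPT}.$$

This proves Proposition 5. ∎

### 3.4 The two applications

**Theorem 2(a).** Let $P$ be the convex hull of the indicator vectors of feasible sets. The FPTAS returns an integral point, so no rounding is needed and $\rho=1$. Apply Proposition 5 and rescale $\varepsilon$.

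**Theorem 2(b).** Let $P$ consist of the vectors $(x_{jh})$, indexed by jobs $j$ and machines $h$, such that:

- $\sum_hx_{jh}\le1$ for every job $j$;
- for every machine $h$, the vector $(x_{jh})_j$ is a convex combination of indicator vectors of job sets that fit on $h$.

This is the configuration relaxation. It is down-closed and contains all feasible assignments. We use two published results.

*Fleischer, Goemans, Mirrokni and Sviridenko [15].* The configuration LP of GAP can be solved within a factor $1-\delta$ in time polynomial in the input size and $1/\delta$. The solution lists the convex combination for each machine explicitly.

*Feige and Vondrák [13], fair contention resolution.* Suppose players request an object independently with probabilities $p_h$, where $0<\sum_hp_h\le1$. An explicit polynomial-time rule awards it to at most one requester. Conditional on requesting, each player receives it with probability exactly

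$$\kappa=\frac{1-\prod_h(1-p_h)}{\sum_hp_h}\ge1-\frac1e.$$

The first result gives the optimization condition. For rounding, fix a rational $\rho\in[1-1/e-\varepsilon,\,1-1/e]$. Let each machine independently sample a job set from its convex combination. Resolve the requests for each job $j$ by the rule above, and keep the resulting assignment of $j$ with probability $\rho/\kappa_j$.

The result is feasible and contains $(j,h)$ with probability exactly $\rho x_{jh}$. So $P$ is $\rho$-tractable. Apply Proposition 5 and rescale $\varepsilon$. ∎

## 4. Proof of Theorem 3

We prove the theorem in a more general setting. Agent $i$ has a finite set $O_i$ of outcomes, including a null outcome $\emptyset$. The feasible profiles form a nonempty subset of $\prod_iO_i$ that is closed under replacing any coordinate by $\emptyset$. In a combinatorial auction, outcomes are bundles and feasible profiles are disjoint allocations.

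Agent $i$ has a private valuation $v_i:O_i\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$. She reports a function $r_i$ of the same kind.

As in [16], receiving an outcome $o$ with $r_i(o)>v_i(o)$ gives her utility $-\infty$. Given the others' reports, call her report *admissible* if this has probability zero. We must show that no admissible report gives higher expected true value than the truth.

The new difficulty is that an agent can understate the value of an outcome and still receive it. She then gets more than her quota. We offset this gain by making the quota depend on a second statistic, which falls whenever she does so.

### The mechanism

Let $x(b)$ maximize $\sum_jb_jr_j(x_j)$ over feasible profiles, and let $\Phi(b)$ be the maximum. Define $M_i$ as before, and put $u_i(t)=r_i(x_i(t,b_{-i}))$. Lemma 4(a) and inequality (2) hold with the same proofs.

Let $\beta=e^{y-1}$, where $y$ is uniform on $[0,1]$. For fixed $b_{-i}$ define

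$$m_i=M_i(1),\qquad \ell_i=\mathbb E_\beta\!\left[\frac{M_i(\beta)}\beta\right],\qquad a_i=\mathbb E_\beta[u_i(\beta)].$$

These satisfy

$$0\le\ell_i\le m_i\le a_i.\tag{4}$$

Indeed, convexity and $M_i(0)=0$ give $M_i(t)/t\le M_i(1)$ for $t\in(0,1]$. Since $\beta\ge y$, we also have $a_i\ge\mathbb E[u_i(y)]=m_i$.

Define the quota

$$H_i=m_i\,e^{\ell_i/m_i-1},$$

with $H_i=0$ if $m_i=0$. By (4), $m_i/e\le H_i\le a_i$.

The mechanism draws $b$ as in Section 2 and computes $x(b)$. It gives agent $i$ the outcome $x_i(b)$ with probability $H_i/a_i$, taken to be zero if $m_i=0$. Otherwise she gets $\emptyset$.

### Welfare

The probability $H_i/a_i$ does not depend on $b_i$. So, given $b_{-i}$, a truthful agent has expected value exactly $H_i$. By (2), the expected welfare is

$$\sum_i\mathbb E[H_i]\ge\frac1e\sum_i\mathbb E[m_i]\ge\frac{e-1}{e^2}\,\mathrm{OPT}.$$

### Truthfulness

Fix agent $i$, the others' reports, and an admissible report $r_i$. Hats denote quantities under $r_i$, and plain symbols denote quantities under $v_i$. We drop the subscript $i$ from $M,m,\ell,a,H$ and compare the two reports conditional on $b_{-i}$.

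If $\hat m=0$, the misreport yields nothing. So suppose $\hat m>0$. Let $\hat o(t)=\hat x_i(t,b_{-i})$, and define her understatement

$$\eta(t)=v_i(\hat o(t))-r_i(\hat o(t)),\qquad D=\mathbb E_\beta[\eta(\beta)].$$

Her outcome is kept with positive probability. By admissibility and Fubini's theorem, for almost every such $b_{-i}$ we have $\eta(t)\ge0$ for almost every $t\in[1/e,1]$. Fix such a $b_{-i}$. Then $D\ge0$, and by (4) her expected true value from misreporting is

$$\frac{\hat H}{\hat a}(\hat a+D)\ \le\ \hat H\Big(1+\frac D{\hat m}\Big).\tag{5}$$

The profile $\hat x(t,b_{-i})$ remains feasible when she tells the truth, and $\Phi(0,b_{-i})$ does not depend on her report. Hence, for every $t$,

$$M(t)\ge\hat M(t)+t\,\eta(t).$$

This has two consequences.

- Dividing by $t$ and averaging over $t=\beta$ gives $\ell\ge\hat\ell+D$.
- Almost everywhere on $[1/e,1]$ we have $M\ge\hat M$. By continuity, $m\ge\hat m>0$.

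Let $z=\hat\ell/\hat m\in[0,1]$. Using $e^s\ge1+s$,

$$\begin{aligned}
H=m\,e^{z-1}e^{\ell/m-z}
&\ge e^{z-1}\big(\ell+(1-z)m\big)\\
&\ge e^{z-1}\big(\hat\ell+D+(1-z)\hat m\big)\\
&=e^{z-1}(\hat m+D)=\hat H\Big(1+\frac D{\hat m}\Big).
\end{aligned}$$

By (5), her truthful value $H$ is at least her value from misreporting. Averaging over $b_{-i}$ completes the proof. ∎

### Value maximizers

A *value maximizer* maximizes the value she receives, subject to never paying more than that value. For combinatorial auctions with such bidders, Fadaei and Bichler [12] show that deterministic truthful mechanisms can guarantee only a $1/n$ fraction of the optimal revenue. They also give a polynomial-time, universally truthful $O(\sqrt m)$-approximation for $m$ goods.

**Corollary 8.** For value maximizers with arbitrary private valuations, there is a prior-free, truthful-in-expectation combinatorial auction whose expected revenue is at least $(e-1)/e^2$ times the optimal welfare.

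*Proof.* Run the mechanism above and charge each bidder her reported value for the bundle she receives. The reports that respect her payment constraint are exactly the admissible ones. Under truthful reports, revenue equals welfare. ∎

## 5. What remains open

Strategyproofness without money costs only a constant factor on every independence system. I have not determined the optimal constant, which lies between about $1.094$ and $e/(e-1)$. The proofs also rely on risk-neutral agents. They do not decide whether a deterministic or universally strategyproof mechanism can achieve a constant on all independence systems.
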